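\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\numero}[1]{\refstepcounter{section}
\begin{center}{\bf \thesection .\ #1}\end{center}\nopagebreak}
\newcommand{\subnumero}[1]{\begin{center}{\em #1}\end{center}\nopagebreak}
\newcommand{\eop}{\hfill $\Box$\vspace{.1in}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\cc}{{\bf C}}
\newcommand{\qq}{{\bf Q}}
\newcommand{\zz}{{\bf Z}}
\newcommand{\Aa}{{\bf A}}
\newcommand{\Pp}{{\bf P}}
\newcommand{\Gg}{{\bf G}}
\newcommand{\LL}{{\bf L}}
\newcommand{\Oo}{{\cal O}}
\newcommand{\Dd}{{\cal D}}
\newcommand{\Mm}{{\cal M}}
\newcommand{\Nn}{{\cal N}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\DR}{\operatorname{DR}}

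\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Properness and Hodge theory for geometric stacks}

The last section of Simpson's paper \cite{Simpson} uses geometric $n$-stacks as
coefficients for the de Rham cohomology of a projective variety. It begins by
mentioning, and setting aside, the problem of doing de Rham theory on the
$n$-stacks themselves. The cohomology groups are easy to define by descent. What
is missing is a substitute for the word ``projective'', on which finiteness, base
change and Hodge theory all depend. Properness in the usual sense will not do: it
forces automorphism groups to be proper, so it already excludes $B\Gg_m$.

The accepted way around this is to turn one of the theorems into a definition. A
morphism is called {\em cohomologically proper} if the higher direct images of all
coherent sheaves are coherent (\cite{HLP}, \cite{KP}, \cite{AHL}, \cite{HallLi}).
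For schemes this is the same as properness. For stacks with infinite stabilizers
no comparable characterization has been available (see \cite{AHL} \S 2). The
examples come from particular constructions, such as good moduli spaces and
$\Theta$-stratifications, and their topology has been studied one construction at
a time.

We show here that in characteristic zero cohomological properness is a
topological condition, and that it can be tested on curves. A punctured curve in a
stack generally has many limits, and these limits have automorphisms. Together
they form a space, whose cohomology is defined by nearby cycles. The main result
(Theorem \ref{main}) is as follows.

\begin{quote}
{\em Let $f:X\to S$ be a morphism from a geometric $n$-stack to a scheme, over
$\cc$. Then $f$ is cohomologically proper if and only if the proper base change
theorem holds for $f$, and this happens if and only if the space of limits of
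every arc has the rational cohomology of a point.}
\end{quote}

There is no hypothesis on $n$, on the singularities or on the homotopy group
sheaves. For a scheme the space of limits is a finite set, and the last condition
is the classical valuative criterion. Both directions have content. In one
direction we get base change, and local constancy of the cohomology in smooth
families, from coherent finiteness alone. In the other we get coherent finiteness
from topology, with no invariant theory. For instance every geometric $n$-stack
with finitely many points is cohomologically proper.

The second result is the Hodge theorem (Theorems \ref{purity} and \ref{hodge}).
Call an algebraic $1$-stack {\em locally reductive} if it has affine diagonal and
its closed points have reductive stabilizers.

\begin{quote}
{\em Let $X$ be locally reductive, or proper over a locally reductive stack. The
decomposition theorem holds for every cohomologically proper morphism $X\to S$. If
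$X$ is smooth and cohomologically proper over $\cc$, then $H^j(X,\qq)$ is a pure
Hodge structure of weight $j$, with $H^{p,q}\cong H^q(X,\bigwedge^p\LL_X)$.}
\end{quote}

Here some condition on stabilizers is unavoidable. The Hodge-de Rham spectral
sequence of $B\Gg_a$ does not degenerate \cite{KP}, and we give a smooth
cohomologically proper stack whose cohomology is not pure. We do not prove a Hodge
theorem for $n\geq 2$.

The closest earlier results are these. Coherence of direct images for proper
morphisms of higher stacks is in Porta-Yu \cite{PortaYu}. Kinjo \cite{Kinjo} proved
base change and preservation of weights for good moduli space morphisms, and his
theorem is the local input to our proof of purity. Hodge-de Rham degeneration for
certain quotient stacks goes back to Teleman \cite{Teleman}. Kubrak and Prikhodko
\cite{KP}, following Deligne-Illusie, proved it for any smooth stack which has a
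model with finite Hodge cohomology over a finitely generated ring. They found such
models for proper stacks and for several classes of quotient and
$\Theta$-stratified stacks. We show that in the locally reductive case a model
always exists. Since formally proper stacks are cohomologically proper, this
answers the degeneration question of Halpern-Leistner and Preygel (\cite{HLP}
Question 1.3.3) for locally reductive stacks.

The passage from coherent finiteness to base change by way of formal completions
is in the spirit of Hartshorne \cite{Hartshorne}. For $1$-stacks with affine
stabilizers, the relation between preservation of compact $\Dd$-modules and the
existence of extra adjoints was developed by Drinfeld and Gaitsgory (\cite{DG},
\cite{Gaitsgory}), and this is the nearest relative known to us of the first
equivalence above. Our argument for the converse is different. We look at the
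lowest degree in which finiteness fails. There the Atiyah class reduces the
question to the structure sheaf, and the Hodge filtration converts it into a
question on de Rham cohomology. The Gauss-Manin connection then makes the failure
visible on a curve.

The definitions and the main statement are in \S 1, and \S 2 collects some
d\'evissages. Base change is proved in \S 3 and finiteness in \S 4. Two examples
follow in \S 5. In \S 6 the criterion is put into a combinatorial form for locally
reductive stacks, which allows reduction modulo $p$. Hodge theory is the subject of
\S 7.

\bigskip

A {\em stack} is a geometric $n$-stack over $\cc$ in the sense of \cite{Simpson},
for some $n$; in particular it is of finite type. Base schemes are separated and of
finite type. Other ground rings occur only in \S\S 6--7, for $1$-stacks. A {\em
proper} morphism is always representable, and a {\em finite} module is a finitely
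generated one. A {\em smaller} closed substack of an integral stack $X$ is one whose
support is not all of $X$.

A {\em chart} is a smooth morphism from an affine scheme. Every stack has a smooth
hypercovering $Y_\bullet$ by charts \cite{Pridham}. We forget the degeneracies, so
that all structure maps are smooth. Quasicoherent complexes, $\Dd$-modules and
constructible complexes (for the classical topology, with complex coefficients) are
defined by descent. All complexes are bounded below, and their cohomology is
computed by totalizing over $Y_\bullet$. Normalization and functorial resolution of
singularities commute with smooth morphisms, so they apply to stacks.

A quasicoherent sheaf $F$ is the union of its coherent subsheaves. Indeed, if $g$ is
a surjective chart, take the inverse images in $F$ of the sheaves
$g_\ast G\subset g_\ast g^\ast F$ for $G\subset g^\ast F$ coherent. Consequently
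coherent sheaves extend from open substacks.

\numero{Definitions}

Let $f:X\to S$ be a morphism from a stack to a scheme. It is {\em cohomologically
proper} if $R^jf_\ast F$ is coherent for every coherent sheaf $F$ and every $j$.
Infinitely many of these sheaves may be nonzero.

For $s\in S(\cc)$ and a constructible complex $K$ on $X$, put
$$
\delta_s(K):=\cone\big((Rf_\ast K)_s\to R\Gamma(X_s,K|_{X_s})\big).
$$
If $K$ is in degrees $\geq r$ then $\delta_s(K)$ is in degrees $\geq r-1$. If
$p:X'\to X$ is proper then $\delta_s(Rp_\ast K')=\delta_s(K')$. We say that $f$ {\em
satisfies base change} if $\delta_t(K)=0$ for every scheme $T\to S$, every
$t\in T(\cc)$ and every constructible $K$ on $X_T$. Taking stalks shows that this is
the usual statement of the proper base change theorem, for $f$ and all its
pullbacks.

An {\em arc} of $X$ over $S$ consists of a smooth curve $C\to S$, a point $c\in C$,
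and a section $\gamma$ of $X_C\to C$ over $C^\circ=C-\{c\}$. We shrink $C$ freely
around $c$, so there is an \'etale coordinate $t$ vanishing only at $c$. Let $\psi$
be the functor of nearby cycles at $c$. It commutes with smooth pullback, so it is
defined on stacks. The {\em cohomology of the space of limits} of the arc is
$$
\Lim(\gamma):=R\Gamma\big(X_c,\psi(R\gamma_\ast\cc)\big).
$$
Its cohomology groups are finite dimensional and are defined over $\qq$. The stalk
of $\psi(R\gamma_\ast\cc)$ at a point $y$ measures the ways in which the points
$\gamma(t)$ approach $y$. The arc has {\em acyclic limits} if the unit
$\cc\to\Lim(\gamma)$ is a quasiisomorphism. If $p:X'\to X$ is proper, an arc
$\gamma$ of $X'$ satisfies $\Lim(\gamma)=\Lim(p\gamma)$.

\begin{lemma}
\label{wang}
Let $K$ be constructible on $X_{C^\circ}$, and let $j:X_{C^\circ}\to X_C$ be the
inclusion. The map $\psi(Rf_\ast K)\to R\Gamma(X_c,\psi K)$ is a quasiisomorphism if
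and only if $\delta_c(Rj_\ast(K\otimes f^\ast L))=0$ for every local system $L$ on
$C^\circ$.

In particular an arc has acyclic limits if and only if
$\delta_c(R(j\gamma)_\ast L)=0$ for all constructible complexes $L$ on $C^\circ$.
\end{lemma}
{\em Proof:}
Let $E$ be the cone of the map in question. By the Wang sequence,
$\delta_c(Rj_\ast(K\otimes f^\ast L))$ is the fiber of monodromy minus the identity
on $E\otimes\psi(L)$. This vanishes if $E=0$. If $E\neq 0$, the monodromy has an
eigenvalue $\lambda$ on one of its finite dimensional cohomology groups, and the
fiber is nonzero for $L$ of rank one with monodromy $\lambda^{-1}$.

For the last statement take $K=R\gamma_\ast\cc$. The cohomology sheaves of any
constructible $L$ are local systems near $c$.
\eop

\begin{theorem}
\label{main}
For a morphism $f:X\to S$ from a geometric $n$-stack to a scheme over $\cc$, the
following are equivalent:
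\newline
(a)\, $f$ is cohomologically proper;
\newline
(b)\, $f$ satisfies base change;
\newline
(c)\, every arc of $X$ over $S$ has acyclic limits.
\end{theorem}

Lemma \ref{wang} gives (b)$\Rightarrow$(c). We prove (a)$\Rightarrow$(b) in \S 3 and
(c)$\Rightarrow$(a) in \S 4.

{\em Remarks:}
\newline
(1)\, The theorem applies to a morphism between two stacks, after pulling back to a
chart of the target.
\newline
(2)\, It is special to characteristic zero. In characteristic $p$ the stack
$B\Gg_a$ has the $\ell$-adic sheaf theory of a point, but $H^1(B\Gg_a,\Oo)$ is
infinite dimensional.

\numero{Basic properties}

A coherent sheaf has a finite filtration whose quotients live on the reduced
irreducible components. So in proving that $X$ is cohomologically proper by
noetherian induction, we may assume that $X$ is integral and that the smaller closed
substacks are cohomologically proper. A coherent sheaf on an integral stack will be
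called {\em negligible} if it vanishes on a dense open substack. The next two lemmas
hold over any noetherian ground ring.

\begin{lemma}
\label{lowest}
Let $X$ be integral over $\Spec R$, with all smaller closed substacks
cohomologically proper. Suppose that $H^j(X,F)$ is finite for all coherent $F$ and
all $j<i$. Let $E$ be a complex with coherent cohomology sheaves, which are
negligible in degrees $<a$. Then $H^j(X,E)$ is finite for $j<i+a$.
\end{lemma}
{\em Proof:}
The terms $H^{j-q}(X,{\cal H}^qE)$ of the hypercohomology spectral sequence are
finite: for $q<a$ because the sheaf is negligible, and for $q\geq a$ because
$j-q<i$.
\eop

\begin{lemma}
\label{stability}
(1)\, Cohomological properness is preserved by base change of finite type.
\newline
(2)\, Let $p:X'\to X$ be proper. If $X$ is cohomologically proper over $S$ then so
is $X'$. The converse holds if $p$ is surjective.
\end{lemma}
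{\em Proof:}
For (1), work locally and extend coherent sheaves, to reduce to the base change
$\Pp^r_S\to S$. By Beilinson's resolution of the diagonal, a coherent sheaf on
$X\times\Pp^r$ is a finite iterated extension of complexes $E_a\boxtimes\Oo(-a)$,
with $E_a$ bounded and coherent on $X$. Their direct images are
$Rf_\ast E_a\boxtimes\Oo(-a)$.

The first half of (2) is the Leray spectral sequence. For the converse, assume $S$
affine, and use noetherian induction and induction on $i$ to place ourselves in the
situation of Lemma \ref{lowest}. Let $p^\ast$ be the underived pullback. The map
$F\to p_\ast p^\ast F$ is injective where $F$ is locally free, because $X$ is reduced
and $p$ is surjective. So the cone $E$ of $F\to Rp_\ast p^\ast F$ satisfies the
hypothesis of Lemma \ref{lowest} with $a=0$. In the exact sequence
$$
H^{i-1}(X,E)\to H^i(X,F)\to H^i(X',p^\ast F)
$$
both outer terms are finite.
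\eop

\begin{lemma}
\label{model}
Let $X$ be an integral stack over $S$. There are a smooth connected scheme $B$ proper
over $S$, a smooth integral stack $X'$ and a proper morphism $X'\to X\times_SB$ with
the following properties:
\newline
---the map $X'\to X$ is surjective, and finite \'etale over a dense open substack;
\newline
---some dense open $X^\circ\subset X'$ is a gerbe over a dense open
$B^\circ\subset B$, with a smooth surjective section $\gamma$ such that
$G=\pi_1(X^\circ,\gamma)$ is a smooth group scheme with connected fibers.
\end{lemma}
{\em Proof:}
By To\"en (\cite{Toen} \S 2), a dense open $X_1\subset X$ is a gerbe over a scheme
$B_1$, and its homotopy sheaves are flat group spaces of finite type. After
shrinking, all of these are smooth and $B_1$ is affine. The map $X_1\to S$ factors
through $B_1$.

Shrinking further, the gerbe acquires a section over a connected finite \'etale cover
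$B^\circ\to B_1$. We may assume that the fundamental group $G_1$ at this section is a
group scheme with $G_1/G_1^0$ finite \'etale. Let $X^\circ$ be the fiber of
$$
X_1\times_{B_1}B^\circ\to B(G_1/G_1^0)
$$
over the base section. It is finite \'etale over $X_1$, and it is a gerbe over
$B^\circ$ with fundamental group $G_1^0$.

Let $\widetilde X$ be the normalization of $X$ in $X^\circ$, and let $B$ be a smooth
compactification of $B^\circ$ over $S$. Take for $X'$ the functorial resolution of the
closure of $X^\circ$ in $\widetilde X\times_SB$.
\eop

We write $\LL$ for the cotangent complex. The next lemma is standard (for $E=\Oo$ see
\cite{KP} \S 1.1).

\begin{lemma}
\label{descent}
Let $X\to B$ be a morphism from a smooth stack to a smooth scheme, and let $E$ be a
quasicoherent complex on $X$. Then
$$
R\Gamma(X,{\textstyle\bigwedge^p}\LL_{X/B}\otimes E)\cong
\Tot R\Gamma(Y_\bullet,{\textstyle\bigwedge^p}\LL_{Y_\bullet/B}\otimes E).
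$$
\end{lemma}
{\em Proof:}
By the transitivity triangle it suffices to show that, for $q>0$ and any $E'$, the
direct images on $X$ of the complexes $\bigwedge^q\LL_{Y_\bullet/X}\otimes E'$
totalize to zero. Pull back to a chart $W\to X$. The functor
$$
W'\mapsto R\Gamma(W',\Omega^q_{W'/W}\otimes E')
$$
on smooth $W$-schemes satisfies \'etale hyperdescent. It therefore satisfies smooth
hyperdescent, since smooth covers have sections locally. By induction on $n$, its
value on the $(n-1)$-stack $Y_k\times_XW$ is the term in question. So the totalization
is its value on $W$, which is zero.
\eop

\numero{Base change}

We first express $\delta_s$ by means of de Rham complexes. We use the Riemann-Hilbert
correspondence for regular holonomic $\Dd$-modules on smooth varieties, including its
compatibility with direct images and duality \cite{Borel}.

\begin{lemma}
\label{comparison}
Let $g:Y\to P$ be a morphism of smooth affine varieties, $Z\subset P$ a closed subset,
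and $\widehat\Oo$ the completion of $\Oo(P)$ along $Z$. Let $\Mm$ be a regular
holonomic $\Dd_Y$-module with analytic de Rham complex $K$. Then
$$
\Gamma(Y,\Omega^\cdot_Y\otimes\Mm)\otimes_{\Oo(P)}\widehat\Oo\;\simeq\;
R\Gamma(Z,(Rg_\ast K)|_Z),
$$
by a chain of quasiisomorphisms which is functorial in $(Y,P,Z,\Mm)$.
\end{lemma}
{\em Proof:}
Put ${\cal C}=g_\ast(\Omega^\cdot_Y\otimes\Mm)$. For an $\Oo$-flat $\Dd_P$-module
${\cal A}$ we have ${\cal C}\otimes_\Oo{\cal A}\simeq\DR(\Nn\otimes{\cal A})$, where
$\Nn$ is a shift of the direct image of $\Mm$ and has regular holonomic cohomology.
Let $\widehat\Oo^{\rm an}$ be the completion of $\Oo^{\rm an}_P$ along $Z$. There are
functorial maps
$$
\Gamma(P,{\cal C})\otimes\widehat\Oo\stackrel{u}{\to}
R\Gamma(Z,{\cal C}\otimes\widehat\Oo^{\rm an})\stackrel{v}{\leftarrow}
R\Gamma(Z,{\cal C}\otimes\Oo^{\rm an}|_Z)\stackrel{w}{\to}R\Gamma(Z,(Rg_\ast K)|_Z).
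$$
The map $w$ is a quasiisomorphism because the Riemann-Hilbert correspondence commutes
with direct images.

The maps $u$ and $v$ depend only on $\Nn$. Let $j$ be the inclusion of $P-Z$. The cone
of $j_!j^\ast\Nn\to\Nn$ is supported on $Z$, so there are two cases to consider.

If $\Nn$ is supported on $Z$, completion has no effect. Then $v$ is a quasiisomorphism,
and $u$ is the comparison between algebraic and analytic de Rham cohomology of a
regular holonomic complex.

If $\Nn=j_!j^\ast\Nn$, the source of $v$ vanishes because the correspondence commutes
with $j_!$. The source and target of $u$ also vanish. Indeed
$\DR(\Nn\otimes{\cal A})=R{\cal H}om_\Dd(\Nn^\vee,{\cal A})$, the dual $\Nn^\vee$ is a
direct image from $P-Z$, and such a complex has no derived $\Oo$-linear maps to a
module ${\cal A}$ which is complete along $Z$.
\eop

Now let $X$ be a smooth stack over a smooth affine variety $P$, and let $s\in P$.
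Write $\widehat\Oo(Y_k)$ for the completion of $\Oo(Y_k)$ along the fiber over $s$.
Apply the lemma to $(Y_k\to P,\{s\})$ and to $(Y_k=Y_k,(Y_k)_s)$, and totalize. For a
regular holonomic module $\Mm$ on $X$ we find that $\delta_s(\DR\Mm)$ is the cone of
\begin{equation}
\label{beta}
\Tot\Gamma(Y_\bullet,\Omega^\cdot\otimes\Mm)\otimes_{\Oo(P)}\widehat\Oo_{P,s}\to
\Tot\Gamma(Y_\bullet,\Omega^\cdot\otimes\Mm)\otimes_{\Oo(Y_\bullet)}
\widehat\Oo(Y_\bullet).
\end{equation}

\begin{proposition}
\label{basechange}
A cohomologically proper morphism satisfies base change.
\end{proposition}
{\em Proof:}
By Lemma \ref{stability} it is enough to show that $\delta_s(K)=0$ for $K$ on $X$
itself. We may assume that $S$ is affine, and then replace it by an affine space $P$
containing it. By truncation we may assume that $K$ is bounded.

If $p$ is a resolution of the support of $K$, the cone of $K\to Rp_\ast p^\ast K$ has
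smaller support. By induction on the support, and Lemma \ref{stability}, we reduce to
the case where $X$ is smooth. Taking perverse cohomology, we may then assume
$K=\DR\Mm$.

We show that (\ref{beta}) is a quasiisomorphism. Filter by the degree $p$ of the
differential forms, and write $\Mm$ as the union of its coherent $\Oo$-submodules $F$.
It suffices to treat the map obtained by replacing $\Omega^\cdot\otimes\Mm$ with
$\Omega^p\otimes F$. Put
$$
Q=\Tot\Gamma(Y_\bullet,\Omega^p\otimes F)=
R\Gamma(X,{\textstyle\bigwedge^p}\LL_X\otimes F),
$$
using Lemma \ref{descent}. The source of the map is $Q\otimes\widehat\Oo_{P,s}$. The
target is the derived completion of $Q$ at $s$, because derived completion commutes
with $\Tot$ and each $\Gamma(Y_k,\Omega^p\otimes F)$ is finite over $\Oo(Y_k)$. By
hypothesis the cohomology modules of $Q$ are finite over $\Oo(P)$, so the two agree.
\eop

\begin{corollary}
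If $f$ is smooth and cohomologically proper, then $R^jf_\ast\cc$ is a local system
with stalks $H^j(X_s,\cc)$.
\end{corollary}
{\em Proof:}
These sheaves are constructible and commute with base change. Over a pointed smooth
curve we have $\psi\cc=\cc$ by smoothness, so Lemma \ref{wang} shows that the
specialization map is an isomorphism. A constructible sheaf with this property along
all curves is locally constant.
\eop

\numero{Finiteness}

The main step is the following.

\begin{proposition}
\label{key}
Let $B=\Spec R$ be smooth and connected of dimension $d$. Let $f:X\to B$ be a morphism
from a smooth integral stack, with a dense open gerbe $X^\circ\to B^\circ$ and a
section $\gamma$ as in Lemma \ref{model}. Suppose that all smaller closed substacks of
$X$ are cohomologically proper over $B$. If $d=0$, or if every arc of $X$ over $B$ has
acyclic limits, then $f$ is cohomologically proper.
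\end{proposition}

The proof occupies the next three subsections. Suppose that the conclusion fails, and
let $i$ be the least integer such that $H^i(X,F)$ is not finite over $R$ for some
coherent $F$. Lemma \ref{lowest} applies with this $i$.

Let $\eta$ be the generic point of $B$. A coherent sheaf $F$ gives a representation
$F_\eta=(\gamma^\ast F)_\eta$ of the connected group $G_\eta$, and $F$ is negligible
exactly when $F_\eta=0$. Since $\gamma^\ast\LL_{X^\circ/B^\circ}=
\LL_{B^\circ/X^\circ}[-1]$ and $\gamma$ is smooth, the complex $\LL_{X/B}$ is
generically in degrees $\geq 1$. Its generic cohomology in degree $1$ is the dual of the
Lie algebra $\mathfrak g$ of $G_\eta$.

\subnumero{The Atiyah class}

\begin{lemma}
\label{structuresheaf}
The module $H^i(X,\Oo)$ is not finite.
\end{lemma}
{\em Proof:}
Choose $F$ with $H^i(X,F)$ not finite and with $\dim F_\eta$ minimal. Then
$F_\eta\neq 0$. Subrepresentations extend to coherent subsheaves, so $F_\eta$ is
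irreducible.

Since $X$ is smooth, $F$ is perfect. Consider its Atiyah class (see \cite{STV}
Appendix A)
$$
{\rm at}_F:F\to F\otimes\LL_{X/B}[1].
$$
The Atiyah class is natural for morphisms of perfect complexes, and ${\rm at}_\Oo=0$.
An element of $H^i(X,F)$ is a morphism $\Oo\to F[i]$, so ${\rm at}_F$ induces zero on
$H^i(X,F)$. Thus $H^i(X,F)$ is a quotient of $H^{i-1}(X,E)$, where $E$ is the cone of
${\rm at}_F$.

Generically, the map induced by ${\rm at}_F$ in degree zero is the infinitesimal action
$F_\eta\to F_\eta\otimes\mathfrak g^\vee$. If $F_\eta$ is a nontrivial irreducible
representation this map is injective, because $G_\eta$ is connected and the
characteristic is zero. Then Lemma \ref{lowest} applies to $E$ with $a=0$, and
$H^i(X,F)$ is finite, contrary to our choice.

Hence $F_\eta$ is the trivial representation of dimension one. The graph of a generic
isomorphism $\Oo\cong F$ extends to a coherent subsheaf of $\Oo\oplus F$. Its two
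projections have negligible kernel and cokernel, so $H^i(X,\Oo)$ is not finite either.
\eop

\subnumero{The Gauss-Manin connection}

Put $m=i+d+3$. Let $N$ be the totalization over $Y_\bullet$ of the derived de Rham
complexes of $Y_k/B$ modulo the $m$-th step of the Hodge filtration \cite{Illusie}. It
is a complex of $R$-modules. By Lemma \ref{descent} it has a finite filtration with
quotients
$$
R\Gamma(X,{\textstyle\bigwedge^p}\LL_{X/B}[-p]),\qquad 0\leq p<m.
$$
The complex $\bigwedge^p\LL_{X/B}[-p]$ is generically in degrees $\geq 2p$. By Lemma
\ref{lowest}, the quotients with $p\geq 1$ have finite cohomology in degrees
$\leq i+1$. Together with Lemma \ref{structuresheaf} this shows that
\begin{equation}
\label{notfinite}
H^i(N)\mbox{ is not finite over }R.
\end{equation}

Choose a nonzero $h\in R$, with zero set $D$, such that:
\newline
---$B-D\subset B^\circ$, and $f$ is smooth over $B-D$;
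\newline
---the relative de Rham cohomology modules of the $Y_k/B$ for $k\leq m$ are finite over
$R[1/h]$.
\newline
The second condition can be met by the generic finiteness theorem of \cite{DeligneED}
II \S 6. Now $N[1/h]=\Tot\Omega^{<m}_{Y_\bullet/B}[1/h]$, so $H^j(N)[1/h]$ is finite for
$j\leq m-2$. If $d=0$ this already contradicts (\ref{notfinite}). Assume from now on
that $d>0$.

Let a hat denote $h$-adic completion, in the derived sense for complexes. Put
$$
A=\Tot\Omega^\cdot_{Y_\bullet/B}\otimes_R\widehat R[1/h],\qquad
A'=\Tot\Omega^\cdot_{Y_\bullet/B}\otimes_{\Oo(Y_\bullet)}\widehat\Oo(Y_\bullet)[1/h],
$$
and let $\Theta$ be the cone of $A\to A'$. The terms of $\Theta$ are flat over $R$.

\begin{lemma}
\label{theta}
The module $H^j(\Theta)$ is finite and projective over $\widehat R[1/h]$ for
$j\leq i+d$, and $H^{i-1}(\Theta)\neq 0$.
\end{lemma}
{\em Proof:}
The cone of $h$ on $\bigwedge^p\LL_{X/B}$ has negligible cohomology sheaves. Therefore
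the cone of $h$ on $N$ has finite cohomology. By Nakayama's lemma for derived complete
modules, all the $H^j(\widehat N)$ are finite over $\widehat R$.

The element $h$ acts invertibly on the cone of $N\otimes\widehat R\to\widehat N$. After
inverting $h$, this map is $A\to A'$ modulo forms of degree $\geq m$. So its cone has
the same cohomology as $\Theta$ in degrees $\leq m-3$.

If $H^{i-1}(\Theta)$ were zero, $H^i(N)\otimes\widehat R$ would be a submodule of
$H^i(\widehat N)$ and so would be finite. The module $H^i(N)[1/h]$ is finite as well,
and $R\to\widehat R\times R[1/h]$ is faithfully flat. This would contradict
(\ref{notfinite}).

For $j\leq m-2$ the modules $H^j(A)$ and $H^j(A')=H^j(\widehat N)[1/h]$ are finite over
$\widehat R[1/h]$. Hence so is $H^j(\Theta)$ for $j\leq m-3=i+d$. The map $A\to A'$ is
induced by the corresponding map of absolute de Rham complexes, so the construction of
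Katz and Oda \cite{KatzOda} gives a connection on $H^j(\Theta)$.

A finite $\widehat R[1/h]$-module with connection is projective. To see this, note that
its Fitting ideals are stable under the derivations of $R$, and so are their inverse
images in $\widehat R$. The completion of $\widehat R$ at a maximal ideal is a power
series ring over $\cc$, whose only stable ideals are $0$ and the unit ideal. So the
Fitting ideals are generated by idempotents.
\eop

\subnumero{Restriction to a curve}

Choose a morphism $B\to\Aa^{d-1}$ which is dominant on each irreducible component of
$D$, and let $C$ be a general fiber. Then $C$ is a smooth curve, and it meets each
component of $D$ in a nonempty finite set. By generic smoothness applied to
$X\to\Aa^{d-1}$, the stack $X_C$ is smooth.

The $R$-module $\Oo(C)$ has Tor dimension $\leq d-1$, so Lemma \ref{theta} gives
$$
H^{i-1}(\Theta\otimes_R\Oo(C))=H^{i-1}(\Theta)\otimes_R\Oo(C).
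$$
The ring $\widehat R$ is a product of regular domains, one for each connected component
of $D$. Each of them remains a domain when $h$ is inverted, and $C$ gives a point of
each of these localizations. Since $H^{i-1}(\Theta)$ is projective and nonzero, the
module displayed above is nonzero.

On the other hand $\Theta\otimes_R\Oo(C)$ is the sum, over the points $c\in C\cap D$, of
the cones $\Theta_c$ of the maps
$$
\Tot\Omega^\cdot_{W_\bullet/C}\otimes_{\Oo(C)}\cc((t))\to
\Tot\Omega^\cdot_{W_\bullet/C}\otimes_{\Oo(W_\bullet)}\widehat\Oo(W_\bullet)[1/t].
$$
Here $W_\bullet=Y_\bullet\times_BC$, the function $t$ is a coordinate at $c$, and the
completion is $t$-adic. We obtain a contradiction by showing that every $\Theta_c$ is
acyclic. Shrink $C$ so that $C\cap D=\{c\}$.

\begin{lemma}
\label{curve}
We have $\delta_c(K)=0$ for every constructible complex $K$ on $X_C$.
\end{lemma}
{\em Proof:}
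Let $j:U\to X_C$ be the inclusion of $U=X^\circ\times_BC^\circ$. Its complement is
pulled back from a smaller closed substack of $X$, which satisfies base change by
Proposition \ref{basechange}. Thus $\delta_c(K)=\delta_c(Rj_\ast j^\ast K)$.

Let $K_0$ be a complex on $U$ in degrees $\geq r$. Since $\gamma:C^\circ\to U$ is
surjective, the map $K_0\to R\gamma_\ast\gamma^\ast K_0$ is injective on cohomology
sheaves in degree $r$. Its cone $K_1$ is therefore again in degrees $\geq r$. The arc
$\gamma$ has acyclic limits, so Lemma \ref{wang} gives
$$
\delta_c(Rj_\ast K_0)\cong\delta_c(Rj_\ast K_1)[-1].
$$
Repeating this $e$ times shows that $\delta_c(Rj_\ast K_0)$ is in degrees $\geq r-1+e$.
As $e$ is arbitrary, it is zero.
\eop

\begin{lemma}
\label{regular}
Each $H^j(\Theta_c)$ is a finite dimensional $\cc((t))$-vector space whose connection
has a regular singularity.
\end{lemma}
{\em Proof:}
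The property is preserved by subquotients and extensions. So it suffices to check it for
the cohomology of $\Omega^\cdot_{W/C}\otimes\cc((t))$ and of
$\Omega^\cdot_{W/C}\otimes\widehat\Oo(W)[1/t]$, for a single $W=W_k$. For the first
complex it is the regularity theorem (\cite{DeligneED} II \S 7).

For the second we may replace $t$ by a root of $t$. By semistable reduction there is
then a proper morphism $W'\to W$, an isomorphism over $t\neq 0$, such that $W'$ is smooth
and its special fiber is a reduced divisor with simple normal crossings. Let $\Lambda$ be
the derived $t$-adic completion of $R\Gamma(W',\Omega^\cdot_{W'/C}(\log))$. The direct
images on $W$ of the sheaves $\Omega^p_{W'/C}(\log)$ are coherent, so our complex is
$\Lambda[1/t]$.

The reduction of $\Lambda$ modulo $t$ has finite dimensional cohomology, since
Steenbrink's complex \cite{Steenbrink} filters it by the de Rham complexes of
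intersections of components of the special fiber. So $H^q(\Lambda)$ is finite over
$\cc[[t]]$. The logarithmic Gauss-Manin connection acts on it, and its image in
$H^q(\Lambda)[1/t]$ is a lattice stable under $t\partial_t$.
\eop

{\em End of the proof of \ref{key}:}
For $\alpha\in\cc$ consider the regular holonomic module
$\Mm_\alpha=\Oo_{X_C}[1/t]\,t^\alpha$. By Lemma \ref{curve}, the map (\ref{beta}) for
$\Mm_\alpha$ and $X_C\to C$ is a quasiisomorphism. Over $t\neq 0$ we have the exact
sequence
$$
0\to\frac{dt}{t}\wedge\Omega^{\cdot-1}_{W_\bullet/C}\to\Omega^\cdot_{W_\bullet}\to
\Omega^\cdot_{W_\bullet/C}\to 0.
$$
It presents the cone of (\ref{beta}) as an extension of $\Theta_c$ by $\Theta_c[-1]$,
with connecting homomorphism $t\partial_t+\alpha$. Hence $t\partial_t+\alpha$ is
bijective on $H^j(\Theta_c)$ for all $\alpha$ and all $j$.

A nonzero regular singular connection over $\cc((t))$ has an eigenvector for
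$t\partial_t$. So Lemma \ref{regular} forces $H^j(\Theta_c)=0$ for all $j$. This is the
contradiction we were looking for.
\eop

{\em Proof of \ref{main}:}
It remains to prove (c)$\Rightarrow$(a). Condition (c) passes to closed substacks, so we
may assume that $X$ is integral and that its smaller closed substacks are cohomologically
proper over $S$. Take $X'\to B$ as in Lemma \ref{model}. Since $X'\to X\times_SB$ is
proper, the arcs of $X'$ over $B$ have acyclic limits.

A smaller closed substack of $X'$ is proper over $Z\times_SB$ for some smaller closed
$Z\subset X$. By Lemma \ref{stability} it is cohomologically proper over $B$. Proposition
\ref{key}, applied over the affine open subsets of $B$, now shows that $X'\to B$ is
cohomologically proper. As $B$ is proper over $S$, the same holds for $X'\to S$, and then
for $X\to S$ by Lemma \ref{stability}.
\eop

\begin{corollary}
\label{finitelymany}
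Let $Z\subset X$ be a closed substack which is cohomologically proper over $\cc$. If $X-Z$
has finitely many isomorphism classes of $\cc$-points, then $X$ is cohomologically proper.
In particular every geometric $n$-stack with finitely many points is cohomologically
proper.
\end{corollary}
{\em Proof:}
Use the same induction. For an integral closed substack not contained in $Z$, the scheme
$B$ of Lemma \ref{model} is a point, and the case $d=0$ of Proposition \ref{key} applies.
\eop

\numero{Examples}

\subnumero{Every finite complex is a space of limits}

Let $\Delta$ be a simplicial complex with vertices $1,\ldots,r$. Let $W\subset\Aa^r$ be
the open set of points whose vanishing coordinates form a face of $\Delta$, possibly the
empty face. Let $T\subset\Gg_m^r$ be the kernel of the product map. Put $X=[W/T]$, mapping
to $\Aa^1$ by the product of the coordinates. This map is an isomorphism over $\Gg_m$, and
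the fiber over $0$ has finitely many points. By Corollary \ref{finitelymany}, the only arcs
which can fail to have acyclic limits are those which tend to $0$ from $\Gg_m$.

For a face $\sigma$, let $X_\sigma\subset X$ be the open substack where the coordinates
outside $\sigma$ are invertible. If $\sigma\neq\emptyset$ then $X_\sigma\to\Aa^1$ is a good
moduli space, so it is cohomologically proper, and such an arc $\gamma$ has acyclic limits
in $X_\sigma$. If $\sigma=\emptyset$ the fiber over $0$ is empty. The Mayer-Vietoris
spectral sequence for the covering by maximal faces therefore gives
$$
H^j(\Lim(\gamma))=H^j(\Delta,\cc).
$$
Thus $X\to\Aa^1$ is cohomologically proper exactly when $\Delta$ is rationally acyclic.
Taking a real projective plane for $\Delta$ shows that rational acyclicity in Theorem
\ref{main} cannot be strengthened to integral acyclicity.

\subnumero{A stack which is not pure}

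Let $E\subset\Pp^2$ be a nodal cubic. Blow up $\Pp^2\times\Pp^2$ along the diagonal copy of
the scheme $2E$. Let $\Gamma$ be the open subset where the exceptional divisor equals the
pullback of $2E$ by each of the two projections. This is a dilatation groupoid of the kind
used in the ramification theory of Abbes and Saito (see \cite{TSaito}).

In local coordinates $z$, with $e$ an equation of $E$, the scheme $\Gamma$ parametrizes
pairs $(z,z')$ together with a vector $v$ such that $z'=z+e(z)^2v$ and $e(z')/e(z)$ is
invertible. So $\Gamma$ is affine over $\Pp^2\times\Pp^2$ and smooth over each factor. On
schemes where $e$ is not a zero divisor it represents an equivalence relation: two maps to
$\Pp^2$ are equivalent if they pull $2E$ back to the same divisor and agree on it. Hence
$\Gamma$ is a groupoid.

The quotient $X=[\Pp^2/\Gamma]$ is smooth with affine diagonal. The image of $\Pp^2-E$ is an
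open substack isomorphic to $\Spec\cc$. Its complement $Z$ is the classifying stack over $E$
of the vector group $T_{\Pp^2}(-2E)|_E$. The cohomology of a vector group is computed by a
Koszul complex, so $Z$ is cohomologically proper. By Corollary \ref{finitelymany}, so is $X$.

Since $\Pp^2\to X$ is smooth and $E\to Z$ is an affine space bundle,
$$
H^3(X,\qq)=H^3_Z(X,\qq)=H^3_E(\Pp^2,\qq)=H_1(E,\qq)(-2)=\qq(-2).
$$
This has weight $4$, so the cohomology of $X$ is not pure.

\numero{Reductive stabilizers}

Let $X$ be locally reductive. By the \'etale slice theorem of Alper, Hall and Rydh
\cite{AHR}, there is an affine \'etale surjection
\begin{equation}
\label{atlas}
U=[\Spec A/GL_r]\to X.
\end{equation}
We use it to replace the spaces of limits by finite simplicial complexes, which make sense in
every characteristic.

In this section $R$ is a field of characteristic zero or a finitely generated $\zz$-algebra.
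We let $X$ be an algebraic $1$-stack of finite type over $R$, with affine diagonal and with a
covering (\ref{atlas}). The terms $U_k$ of its \v{C}ech nerve are again quotients of affine
schemes by $GL_r$. The scheme $M_k=\Spec\Gamma(U_k,\Oo)$ is of finite type over $R$
\cite{Seshadri}, and $\pi_k:U_k\to M_k$ is cohomologically proper (\cite{FvdK}; see also
\cite{KP} \S 3). Let $e$ bound the number of points in a geometric fiber of $U\to X$.

A {\em valued point} $(x,V)$ consists of a valuation ring $V$ over $R$ with algebraically
closed fraction field $K$, and a point $x\in X(K)$. A lifting $u$ of $x$ to $U_k$ is a tuple
$(u_0,\ldots,u_k)$ of liftings to $U$. Call it {\em bounded} if $\pi_k(u)\in M_k(V)$. Omitting,
repeating or permuting entries gives morphisms between the $M_k$, and so preserves boundedness.
The bounded tuples are therefore the ordered simplices of a simplicial complex $\Sigma(x,V)$
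with at most $e$ vertices. The empty complex is not considered acyclic.

\begin{proposition}
\label{combinatorial}
(1)\, If $R$ is a field of characteristic zero and $X$ is cohomologically proper over $R$, then
every $\Sigma(x,V)$ is $\qq$-acyclic.
\newline
(2)\, If every $\Sigma(x,V)$ is $R$-acyclic, then $X$ is cohomologically proper over $R$.
\end{proposition}
{\em Proof:}
Both parts use the following construction. Let $B$ be an integral projective $R$-scheme, and let
$x$ be a point of $X$ over the function field of $B$. Let $X'\subset X\times B$ be the reduced
closure of $x$, and put $U'_k=U_k\times_XX'$. The liftings of $x$ to $U_k$ form a finite scheme
over the function field. Let $M'_k\subset M_k\times B$ be the reduced closure of its image. Then
$U'_k$ maps to $M'_k$, and this map is cohomologically proper by Lemma \ref{stability}.

By flattening \cite{RG} we may blow up $B$ so that $M'_k\to B$ is quasifinite for $k<e$. It is
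then quasifinite for all $k$, because $U_k$ is a finite disjoint union of open and closed
substacks of the $U_l$ with $l<e$.

Let $O$ be a strictly henselian local ring of $B$. Then $M'_k\otimes O$ is the disjoint union of a
finite $O$-scheme and a scheme with empty closed fiber. Write $U'_k\otimes O=U^+_k\sqcup U^-_k$ for
the corresponding decomposition. The $U^+_k$ form a simplicial stack, \'etale over $X'_O$. For a
quasicoherent sheaf $F$ on $X'_O$ we get a triangle
\begin{equation}
\label{triangle}
\Tot R\Gamma(U^-_\bullet,F)\to R\Gamma(X'_O,F)\to\Tot R\Gamma(U^+_\bullet,F).
\end{equation}
If $F$ is coherent, the last term has finite cohomology over $O$.

Let $y\in X'_O(K)$ be a geometric point, and let $V$ be a valuation ring of $K$ dominating the image
of $O$. We claim that the fiber of $U^+_\bullet$ over $y$ is $\Sigma(y,V)$. A $K$-point of a finite
$O$-scheme extends to $V$, so the liftings in $U^+_k$ are bounded. Conversely a $V$-point of
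$M'_k\otimes O$ meets the closed fiber, so it lies in the finite part. This proves the claim.

For (1), let $(x,V)$ be given. The point $x$ is defined over a finitely generated subfield of $K$,
which we take as the function field of $B$. The ring $V$ has a center on $B$, and being strictly
henselian it dominates some $O$ as above. So $x$ gives a point $y\in X'_O(K)$.

For coherent $F$ the middle term of (\ref{triangle}) now has finite cohomology, and hence so does the
first term. That term is killed by tensoring with the Koszul complex on generators of the maximal
ideal of $O$, since the $U^-_k$ have empty closed fiber. By Nakayama's lemma it is zero. Passing to
the limit, it is zero for every quasicoherent $F$.

Take $F=y_\ast\Oo$, noting that $y$ is an affine morphism. The first term of (\ref{triangle}) is then
the complex of $K$-valued cochains on the full simplex of liftings of $x$, relative to $\Sigma(x,V)$.
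So $\Sigma(x,V)$ is $\qq$-acyclic.

For (2), let $x$ run through the generic points of $\Spec A$. The resulting stacks $X'$ are proper over
$X$ and together they cover it. By Lemma \ref{stability} it suffices to show that each $X'\to B$ is
cohomologically proper, and this may be checked locally for the \'etale topology on $B$.

The decomposition over $O$ is defined over an affine \'etale neighborhood $B_1$ of the chosen point,
with the finite parts of the $M'_k$ finite over $B_1$. The set of points of $X'_{B_1}$ where the fiber of
$U^+_\bullet$ is not $R$-acyclic is constructible. By the claim its inverse image in $X'_O$ is empty, so
it becomes empty after shrinking $B_1$.

On each chart of $X'_{B_1}$ the free sheaves of $R$-modules generated by the \'etale schemes $U^+_k$ now
form a resolution of the constant sheaf $R$, as one sees on stalks. Hence
$R\Gamma(X'_{B_1},F)=\Tot R\Gamma(U^+_\bullet,F)$. For coherent $F$ this has finite cohomology over
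$\Oo(B_1)$.
\eop

\begin{theorem}
\label{spreading}
A locally reductive stack which is cohomologically proper over $\cc$ has a cohomologically proper model
over a finitely generated subring of $\cc$.
\end{theorem}
{\em Proof:}
Choose a model of $X$ and of the covering (\ref{atlas}) over a finitely generated $R\subset\cc$. By flat
base change, it is cohomologically proper over the fraction field of $R$.

We claim that there is a nonzero $a\in R$ such that $\Sigma(x,V)$ is $\qq$-acyclic whenever $a$ is
invertible in $V$. If not, choose a counterexample $(x_a,V_a)$ for each $a$, and lift $x_a$ to $\Spec A$.
Take an ultrafilter on $R-\{0\}$ containing, for every $a$, the set of multiples of $a$. The ultraproduct
is a valued point $(x,V)$ in which every nonzero element of $R$ is invertible.

The liftings of a point of $\Spec A$ to $U_k$ are points of the affine scheme $\Spec A\times_XU_k$, which is
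of finite type over $R$. Boundedness means that finitely many fixed functions take values in the valuation
ring, and only $k<e$ matters. So the isomorphism type of $\Sigma$ is a first order property. By \L o\'s's
theorem $\Sigma(x,V)$ is isomorphic to some $\Sigma(x_a,V_a)$. This contradicts Proposition
\ref{combinatorial} (1) over the fraction field, and proves the claim.

There are only finitely many complexes with at most $e$ vertices. Invert $a$, and also an integer killing the
torsion in the homology of all these complexes. Then every $\Sigma(x,V)$ is $R$-acyclic, and Proposition
\ref{combinatorial} (2) applies.
\eop

\numero{Hodge theory}

Throughout this section $X$ is a $1$-stack over $\cc$ with a proper morphism to a locally reductive stack
$X_0$.

\subnumero{Weights}

We use Saito's mixed Hodge modules \cite{Saito}, extended to stacks by Tubach \cite{Tubach}. Weights are
defined on charts. Inverse images, extensions by zero and proper direct images preserve the condition of
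having weights $\leq w$, and this condition can be tested on stalks. Direct images from stacks with affine
stabilizers preserve the condition of having weights $\geq w$. Finally, Kinjo's theorem (\cite{Kinjo} Theorem
1.1) says that direct image along the good moduli space morphism of a stack with affine diagonal preserves
purity. Consequently it preserves weights $\leq w$.

\begin{theorem}
\label{purity}
Let $f:X\to S$ be cohomologically proper, and let $K$ be a bounded complex of mixed Hodge modules on $X$ which
is pure of weight $w$. Then $Rf_\ast K$ is pure of weight $w$. In particular it is the direct sum of its shifted
perverse cohomology objects, and these are semisimple.
\end{theorem}
{\em Proof:}
The morphism $X\to X_0\times S$ is proper. Its image is locally reductive, and is cohomologically proper over $S$
by Lemma \ref{stability}. So we may assume that $X$ is locally reductive. We have to show that $Rf_\ast$ preserves
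weights $\leq w$.

Suppose first that $K$ has weights $\leq w$, and that its stalks vanish except at one isomorphism class of
$\cc$-points. Use the covering (\ref{atlas}). The pullback of $K$ to $U_k$ has nonzero stalks at finitely many
points, so $R\pi_{k\ast}K$ is supported on a finite subset of $M_k$. By Kinjo's theorem it has weights $\leq w$.
Therefore $H^q(U_k,K)$ has weights $\leq w+q$. The spectral sequence
$$
E_1^{k,q}=H^q(U_k,K)\Rightarrow H^{k+q}(X,K)
$$
shows that $R\Gamma(X,K)$ has weights $\leq w$.

In general, stratify $X$ by gerbes. We may assume that $K$ is the extension by zero of a complex $K^\circ$ of weights
$\leq w$ on a locally closed substack $X^\circ$, which is a gerbe over a variety $B^\circ$. Let $B$ be a
compactification of $B^\circ$ over $S$. Let $K'$ be the extension by zero of $K^\circ$ along the immersion
$X^\circ\to X\times_SB$. The projection to $X$ is proper and sends $K'$ to $K$. So $Rf_\ast K$ is the direct image,
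under the proper map $B\to S$, of the complex $Rf_{B\ast}K'$.

By Theorem \ref{main}, the stalk of $Rf_{B\ast}K'$ at $b$ is the cohomology of the restriction of $K'$ to the fiber
over $b$. This restriction is zero if $b\notin B^\circ$. Otherwise it is of the kind treated above. Thus
$Rf_{B\ast}K'$ has weights $\leq w$, and so does $Rf_\ast K$.
\eop

\subnumero{The Hodge filtration}

\begin{theorem}
\label{hodge}
Suppose that $X$ is smooth and cohomologically proper over $\cc$. Then $H^j(X,\qq)$ is pure of weight $j$. The spectral
sequence
$$
E_1^{p,q}=H^q(X,{\textstyle\bigwedge^p}\LL_X)\Rightarrow H^{p+q}(X,\cc)
$$
degenerates at $E_1$, and the filtration on its abutment is Deligne's Hodge filtration. Consequently there is a canonical
decomposition
$$
H^j(X,\cc)=\bigoplus_{p+q=j}H^{p,q},\qquad
H^{p,q}\cong H^q(X,{\textstyle\bigwedge^p}\LL_X),\qquad\overline{H^{p,q}}=H^{q,p}.
$$
\end{theorem}
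{\em Proof:}
Purity is Theorem \ref{purity} for the constant sheaf.

Replace $X_0$ by the image of $X$, which is cohomologically proper by Lemma \ref{stability}. By Theorem \ref{spreading} it
has a cohomologically proper model over a finitely generated ring $R\subset\cc$. After enlarging $R$, we may assume that $R$
is smooth over $\zz$ and that $X$ has a smooth model $X_R$ proper over the model of $X_0$. All the modules
$H^q(X_R,\bigwedge^p\LL_{X_R/R})$ are then finite. Kubrak and Prikhodko \cite{KP} prove that the spectral sequence degenerates
for any smooth stack with such a model.

It remains to compare the two filtrations in a given degree $j$. Truncate $Y_\bullet$ at a level much larger than $j+\dim R$.
Choose compatible smooth compactifications $\overline Y_\bullet$ with normal crossings boundary. Restriction
$$
\Tot R\Gamma(\overline Y_\bullet,\Omega^\cdot(\log))\to\Tot R\Gamma(Y_\bullet,\Omega^\cdot)
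$$
is a quasiisomorphism, and it respects the filtrations by degree of forms. On $H^j$ the source induces Deligne's filtration
$F_{\rm D}$, and its spectral sequence degenerates \cite{DeligneHodge}. The target induces our filtration $F$. Thus
$F^a_{\rm D}\subset F^a$ for all $a$. Write $h^p_{\rm D}$ and $h^p$ for the dimensions of the graded pieces. Each of these two
sequences sums to $\dim H^j$.

Spread this situation out over $R$, enlarging $R$ if necessary. The Hodge and de Rham cohomology modules of both sides are finite
in the range of degrees we need. After localizing $R$ they are free in that range, and restriction is an isomorphism on $H^j$.
Reduce modulo a maximal ideal. In total degree $j$ all the dimensions are unchanged, and restriction is still an isomorphism.

The canonical truncations of the two de Rham complexes now give increasing filtrations $G^{\rm D}_a$ and $G_a$ on $H^j$, and
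restriction sends $G^{\rm D}_a$ into $G_a$. By the Cartier isomorphism and its logarithmic version (\cite{Katz} \S 7), the terms of
total degree $j$ in the corresponding spectral sequences have dimensions $h^p_{\rm D}$ and $h^p$. These sum to $\dim H^j$, so all of
these terms survive. Therefore
$$
\sum_{p\leq a}h^p_{\rm D}=\dim G^{\rm D}_a\leq\dim G_a=\sum_{p\leq a}h^p.
$$
This says that $\dim F^{a+1}_{\rm D}\geq\dim F^{a+1}$. Together with the inclusion above it gives $F_{\rm D}=F$.
\eop

{\em Remark:} The theorem applies to any smooth stack with affine diagonal and a proper good moduli space, whether or not it is a
global quotient. By Theorem \ref{main} it applies equally to smooth locally reductive stacks with no moduli space at all, provided
that their arcs have acyclic limits. The second example of \S 5 shows that the assumption on stabilizers cannot be dropped.

\end{document}
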